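\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\z}{\mathfrak z}
\newcommand{\B}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\nl}{\mathrm{nl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Well-posedness for the Drinfeld--Sokolov hierarchies}
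\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global well-posedness in $H^s(\R)$, $s>-\frac12$, for every flow of every modified Drinfeld--Sokolov hierarchy, on any constant background, and of every Hermitian AKNS hierarchy. For the Gelfand--Dickey hierarchies we obtain local well-posedness at a regularity which does not depend on the flow. We also show that the $\tau$ function of the KdV hierarchy has no continuous extension to $H^{-1}$. The proof of well-posedness has three parts:
\begin{enumerate}
\item A block diagonalization of the Lax operator in sectors of the spectral plane.
\item Conserved energies which are uniformly convex near zero.
\item A Liouville theorem for the transfer matrix in time, which takes the place of local smoothing.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gelfand--Dickey equations
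\begin{equation}\label{eq:GD}
L_t=[(L^{m/n})_+,L],\qquad L=\partial^n+u_2\partial^{n-2}+\dots+u_n,\qquad n\nmid m,
\end{equation}
form the KdV hierarchy if $n=2$. For $n=3$ they contain the good Boussinesq, the Sawada--Kotera and the Kaup--Kupershmidt equation. Drinfeld and Sokolov \cite{DS} attached hierarchies of this kind to all affine Kac--Moody algebras, together with modified hierarchies which are related to them by Miura maps. The AKNS hierarchy has a similar family of relatives \cite{FK}. A large part of the classical integrable equations in one space dimension belongs to one of these two families.

Their low regularity theory has been developed mainly in rank one, that is, for $2\times2$ Lax operators. Kappeler and Topalov \cite{KaT} solved KdV in $H^{-1}$ on the circle. Killip and Visan \cite{KV} did so on the line by their method of commuting flows, and the exponent is optimal by Molinet \cite{Mo}. Bringmann, Killip and Visan \cite{BKV} treated the fifth order KdV equation. Harrop-Griffiths, Killip and Visan \cite{HKV} treated NLS and mKdV in $H^s$, $s>-\frac12$. Klaus, Koch and Liu \cite{KKL} reached $H^{-1}(\R)$ for the whole KdV hierarchy, by passing to the Gardner hierarchy in $L^2$. The last three papers depend on local smoothing estimates for the difference between a flow and its approximation, and hence on detailed knowledge of the nonlinearity. The higher mKdV and NLS flows are studied in \cite{Gr,Ad,LW}, at a regularity which increases with the order of the flow. Kotani \cite{Ko} and Kong, Kotani and Zhang \cite{KKZ} construct the KdV flows for smooth nondecaying data from Weyl functions.

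In higher rank, inverse scattering is available for generic rapidly decaying potentials \cite{BC,BDT}. The results in Sobolev spaces known to us do not use the Lax pair. Kishimoto \cite{Ki} showed that $H^{-1/2}$ is the threshold for local well-posedness of the good Boussinesq equation. Fifth order equations of KdV type are locally well-posed in $H^2$ \cite{GKK,KP1}, and higher order equations at high regularity \cite{KP2}. Solutions of the good Boussinesq equation can blow up \cite{KL}, so there is no unrestricted global theory for \eqref{eq:GD}.

\bigskip

We show that neither the rank nor the order of the flow matters. Let $\g\subset\mathfrak{gl}_n(\C)$ be a complex Lie algebra and let $J\in\g$ be a normal matrix. We write $\g=\g^\parallel\oplus\g^\perp$ for the kernel and the range of $\ad J$, and $\z$ for the center of $\g^\parallel$. As in \cite{Mi}, a reduction is given by an automorphism $\sigma$ of order $d$ and an antilinear involution $\rho$ of the Lie algebra $\g$, with $\sigma J=\omega J$, $\omega=e^{2\pi i/d}$, and $\rho J=J$. Put
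\[ \p_\C=\{X\in\g^\perp:\sigma X=X\},\qquad \p=\{X\in\p_\C:\rho X=X\}. \]
The Lax operator is $\partial-zJ-Q$ with $Q=b+q$, where $b\in\p$ is constant and $q:\R\to\p$. We always assume
\begin{itemize}
\item[(H)] All elements of $\p$ are Hermitian, or all are skew-Hermitian.
\end{itemize}
If $b\neq0$ we also assume
\begin{itemize}
\item[(A)] The algebra $\g^\parallel$ is abelian and consists of diagonalizable matrices, and $\ker(\sigma-1)$ is abelian and equal to $\p_\C$.
\end{itemize}
There is a unique formal series $\mu=\sum_{j\ge1}\mu_jz^{-j}$ with values in $\g^\perp$ such that
\begin{equation}\label{eq:gauge}
e^{-\mu}(\partial-zJ-Q)e^{\mu}=\partial-zJ-D,\qquad D\in\g^\parallel .
\end{equation}
Its coefficients are differential polynomials in $Q$ \cite{DS}. We call a function $H(z)$ \emph{symmetric} if $\sigma H(z)=H(\omega z)$ and $\rho H(z)=H(\bar z)$. Given a symmetric polynomial $H$ with values in $\z$, let $\cR=e^\mu He^{-\mu}=\sum_j\cR_jz^j$, with polynomial part $\cR_+$. The corresponding equation of the hierarchy is
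\begin{equation}\label{eq:flow}
Q_t=[J,\cR_{-1}],\qquad\text{equivalently}\qquad[\partial_t-\cR_+,\partial-zJ-Q]=0 .
\end{equation}

\begin{theorem}\label{th:main}
For $q_0\in H^\infty(\R;\p)$ equation \eqref{eq:flow} has a unique solution $b+q$ with $q\in C(\R;H^\infty)$ and $q(0)=q_0$. Write $q(t)=\Phi_{tH}q_0$. For all $s>-\frac12$ and all $m$, the map $(H,q_0)\mapsto\Phi_Hq_0$ extends to a continuous map
\[ \{H:\deg H\le m\}\times H^s(\R;\p)\to H^s(\R;\p). \]
It satisfies $\Phi_H\Phi_{H'}=\Phi_{H+H'}$ and $\|\Phi_Hq\|_{H^s}\le C\|q\|_{H^s}$, with $C$ independent of $H$ and uniform for $q$ in bounded sets.
\end{theorem}

The hypotheses hold in the following cases.
\begin{enumerate}
\item \emph{All modified Drinfeld--Sokolov hierarchies}, twisted or not, with any $b$. Here $\g$ is simple and $\sigma$ is a Coxeter automorphism. In the adjoint representation the canonical generators can be normalized so that $e_i^*=f_i$ and so that they are fixed by a conjugation $\rho$. Since $\sum a_i^\vee h_i=0$, the cyclic element $J=\sum(a_i^\vee)^{1/2}e_i$ is normal. The space $\p$ is the real span of the $h_i$, and (H) and (A) hold; see \cite[Chapters 8 and 14]{Kac}. For $\g=\mathfrak{sl}_2$ and $b\neq0$ this is the Gardner hierarchy of \cite{KKL}.
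\item \emph{The AKNS hierarchies of any rank}, with $b=0$. Take $d=1$, $J$ imaginary diagonal and $\rho X=-X^*$. This gives the $N$-wave, the Manakov and the focusing matrix NLS hierarchies. The choice $J=iS$, $S=\diag(1_k,-1_l)$, $\rho X=-SX^*S$ gives the defocusing ones. Adding $\sigma X=-X^t$ gives the vector mKdV and the Sasa--Satsuma hierarchies.
\end{enumerate}
The exponent $-\frac12$ is the scaling exponent. It cannot be reached in this generality, because of norm inflation for NLS \cite{HKV}.

For \eqref{eq:GD} we write $L=L_0+\sum_{j\ge2}u_j\partial^{n-j}$, where $L_0=\partial^n+\dots$ has real constant coefficients and no term of order $n-1$. We take real $u=(u_j)$ in $X^s=\prod_{j=2}^nH^{s+1-j}(\R)$.

\begin{theorem}\label{th:GD}
Let $n\geq2$ and $n\nmid m$.
\begin{enumerate}
\item Let $L_0=\partial^n$ and $s>\frac{n-2}2$. For every ball in $X^s$ there is $t_0>0$ such that \eqref{eq:GD} has a unique solution $u\in C([-t_0,t_0];H^\infty)$ for all $H^\infty$ data in the ball. The solution map extends continuously from the ball to $C([-t_0,t_0];X^s)$.
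\item Suppose that $L_0$ has $n$ distinct real characteristic roots, and let $s\ge\frac{n-2}2$. Then the same holds on one small ball for all $t_0$, and the solutions are globally bounded in $X^s$.
\end{enumerate}
\end{theorem}

For $n=2$ and $n=3$ the exponent $\frac{n-2}2$ matches the thresholds in \cite{Mo,Ki}. The Sawada--Kotera and Kaup--Kupershmidt hierarchies are the flows with $n=3$ and odd $m$ on the operators $(\partial^2-U)\partial$ and $\partial^3-4U\partial-2U'$. The equations of these names are the case $m=5$.

\begin{corollary}\label{cor:SK}
The Sawada--Kotera and the Kaup--Kupershmidt equation are locally well-posed in $H^s(\R)$ for $s>-\frac12$. For $\beta>0$ all flows of their hierarchies are globally well-posed on
\[ \{U\in\beta^2+H^{-1}(\R):-\partial^2+U\text{ is positive definite}\}. \]
\end{corollary}

Klaus, Koch and Liu ask whether the $\tau$ function of the KdV hierarchy extends continuously to $H^{-1}$. For Schwartz solutions
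\[ \log\tau=-\frac12\int_x^\infty(y-x)\,u(y,t_1,t_2,\dots)\,dy \]
up to an affine function of $(x,t_1,t_2,\dots)$. This is the ambiguity which remains when the second derivatives of $\log\tau$ are prescribed. The answer is negative.

\begin{theorem}\label{th:tau}
There are Schwartz functions $u_j\to0$ in $H^{-1}(\R)$ with the following property. Let $N\ge1$, and let $\tau_j(t)$ be the $\tau$ function of $u_j$ at $x=0$ along the $N$th KdV flow. Then $\tau_j(t)\tau_j(-t)\tau_j(0)^{-2}\to0$ for every $t\neq0$.
\end{theorem}

The quotient does not depend on the normalization, and it equals $1$ for $u=0$. The Baker--Akhiezer functions, on the other hand, do extend; see Remark \ref{rem:BA}.

Throughout, well-posedness means continuous extension of the solution map from smooth data, as in \cite{KV,HKV}. We make no claim about the equation for rough data in the sense of distributions, and none about the circle.

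The proof of Theorem \ref{th:main} never looks at the nonlinearity in \eqref{eq:flow}. Its main points are these.
\begin{enumerate}
\item We solve \eqref{eq:gauge} only away from the continuous spectrum, where it is a perturbative problem. The formal version is from \cite{DS}, and analytic versions go back to \cite{BC}.
\item We approximate by flows with rational $H$. This is the idea of Killip and Visan \cite{KV}. The conserved energies are modelled on those of Koch and Tataru \cite{KT} and of Killip, Visan and Zhang \cite{KVZ}.
\item The solution operator of the time part of the Lax pair is holomorphic across the spectrum. The maximum principle gives compactness, and Liouville's theorem identifies the limit. Entire matrices of this type appear in \cite{SW,Ko,Re}, and the Liouville argument resembles Bennewitz's proof \cite{Be} of the Borg--Marchenko theorem.
\item Convexity and time reversal turn weak into strong convergence.
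\end{enumerate}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We state four propositions and deduce the theorem from them. Their proofs follow in Sections \ref{sec:diag}--\ref{sec:transfer}.

\subsection{Scaling and the diagonalization}
The hierarchy is invariant under the substitution $Q^{(a)}=a^{-1}Q(\cdot/a)$, $H^{(a)}(z)=H(az)$. For $a\ge1$
\begin{equation}\label{eq:scaling}
\|q^{(a)}\|_{H^s}\le a^{-\frac12-\min(s,0)}\|q\|_{H^s}.
\end{equation}
Fix $s$, $m$ and $s_0\in(-\frac12,0]$ with $s_0<s$, and put $\gamma=s_0+\frac12$. The set
\[ \Sigma=\{z:\re(z\alpha)=0\text{ for some eigenvalue }\alpha\ne0\text{ of }\ad J\} \]
is a finite union of lines. By Dirichlet's approximation theorem there is a multiple $p$ of $d$ with $p\ge m+2$, $p>2s$ and $|\arg z^p|\le\frac\pi4$ on $\Sigma$. Hence
\[ \Omega=\{z:|z|\ge\tfrac12,\ \re z^p\le\tfrac12|z|^p\} \]
keeps a positive angular distance from $\Sigma$.

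Let $\eps>0$ be small, depending on the algebraic data and on $s_0,s,p$. We assume $|b|\le\eps$ and put $\B=\{q:\|q\|_{H^{s_0}}<\eps\}$. For use in Section \ref{sec:GD}, the propositions allow $b$ and $q$ to have values in $\p_\C$. A superscript $0$ denotes the value at $q=0$.

\begin{proposition}\label{prop:diag}
For $z\in\Omega$ and $q\in\B$ equation \eqref{eq:gauge} has a solution $\mu(x,z;q)$, $D(x,z;q)$, holomorphic in $(z,q)$, with the following properties.
\begin{enumerate}
\item The functions $\mu^0$ and $D^0$ are constant in $x$, and holomorphic for $|z|\ge\frac12$ and at infinity. Moreover $\mu-\mu^0\in H^{s_0+1}$ and $\|\mu\|_{L^\infty}\le C\eps|z|^{-\gamma}$.
\item The map $q\mapsto\mu(x,z;q)$ is weakly sequentially continuous. For each $z$ the function $\mu(\cdot,z;q)$ determines $q$.
\item We have $D=D^0+D^\lin q+D^\nl$. The Fourier multiplier $D^\lin$ vanishes if $b=0$. The term $D^\nl$ is at least quadratic in $q$, and
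\[ A(z;q)=\int\tr(JD^\nl)\,dx \]
is well defined.
\item The formal series is the asymptotic expansion of $\mu$ in $L^\infty$, uniformly for $q$ in bounded subsets of $H^\infty$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:energy}
There is a holomorphic function $F$ on $\B\cap H^s$, which is a convergent linear combination of values of $A$ and $\partial_zA$, and a bounded quadratic form $B$ on $H^s$, such that
\begin{align}
|F(q)-B(q)|&\le C\eps\|q\|_{H^s}^2,\label{eq:F1}\\
\re B(q)&\ge c\|q\|^2_{H^s}\qquad\text{if $q$ has values in $\p$}.\label{eq:F2}
\end{align}
If $\|q\|_{H^s},\|\tilde q\|_{H^s}\le\eps/2$, then
\begin{equation}\label{eq:F3}
|F(\tilde q)-F(q)-F'(q)(\tilde q-q)-B(\tilde q-q)|\le C\eps\|\tilde q-q\|_{H^s}^2 .
\end{equation}
The constants $c,C>0$ do not depend on $\eps$ and $b$.
\end{proposition}

\subsection{The approximate flows}
Let $H$ have values in $\z$ and be holomorphic for $|z|\ge\frac12$, with $H=O(|z|^m)$ and $\sigma H(z)=H(\omega z)$. Let $|\lambda_0|\le\eps$. Except in Section \ref{sec:GD}, $H$ is a symmetric polynomial and $\lambda_0=0$. For large $\kappa$ put
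\[ r_\kappa(z)=\frac1{1+\kappa^{-p}(z^d+\lambda_0)^{p/d}} . \]
The poles $z_l$ are simple and lie in the interior of $\Omega$, and $|z_l|/\kappa\to1$. We have $|r_\kappa|\le2$ where $|z|\le\kappa/2$ and where $\re z^p\ge\frac12|z|^p$. With $\cR=e^\mu He^{-\mu}$ the approximate flow is
\begin{equation}\label{eq:approx}
q_t=-\sum_l[J,\Res_{z_l}(r_\kappa\cR)] .
\end{equation}

\begin{proposition}\label{prop:approx}
For every $s'\ge s_0$ the right hand side of \eqref{eq:approx} is a locally Lipschitz map $\B\cap H^{s'}\to H^{s'+1}(\R;\p_\C)$ which is bounded on bounded sets. It has values in $\p$ if $b$ and $q$ do, $H$ is symmetric and $\lambda_0=0$. As $\kappa\to\infty$ it converges in $L^\infty$ to $[J,\cR_{-1}]$, uniformly on bounded subsets of $H^\infty$. The flow conserves $A(z)$. This is also true if $A$ is formed with another admissible $p$ from a sufficiently rescaled solution.
\end{proposition}

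\subsection{A Liouville theorem}
Put $\cH=e^{-\mu^0}\cR^0_+e^{\mu^0}$. This function is linear in $H$, and we will see that it has values in $\z$. For $b=0$ it is the polynomial $H$.

\begin{definition}\label{def:image}
Let $q,\tilde q\in\B$. We call $\tilde q$ an \emph{$H$-image} of $q$ if for every $x$ there is an entire function $T:\C\to GL_n(\C)$ with $\log\|T^{\pm1}\|\le C(1+|z|^p)$ such that
\[ T(z)=e^{\mu(x,z;\tilde q)}\,e^{\cH(z)}\,\Theta(z)\,e^{-\mu(x,z;q)},\qquad z\in\Omega,\ |z|\ge1, \]
where $\Theta$ commutes with $\z$ and $\Theta(z)\to1$ as $z\to\infty$ in $\Omega$.
\end{definition}

If $\tilde q$ is an $H$-image of $q$, then $q$ is a $(-H)$-image of $\tilde q$, and every $H'$-image of $\tilde q$ is an $(H+H')$-image of $q$.

\begin{lemma}\label{lem:unique}
Each $q\in\B$ has at most one $H$-image.
\end{lemma}

\begin{proof}
By the preceding remark it suffices to show that a $0$-image $\tilde q$ of $q$ equals $q$. In this case $T\to1$ in $\Omega$. Outside a disc, the complement of $\Omega$ consists of sectors of opening $\frac{2\pi}{3p}<\frac\pi p$. By the Phragm\'en--Lindel\"of theorem $T$ is bounded, so $T\equiv1$. Since $J\in\z$, we obtain $e^{\ad\mu(\tilde q)}J=e^{\ad\mu(q)}J$. The map $\mu\mapsto e^{\ad\mu}J$ is injective near $0$ in $\g^\perp$. Hence $\mu(\tilde q)=\mu(q)$ for all $x$, and $\tilde q=q$.
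\end{proof}

\begin{proposition}\label{prop:limit}
Let $\kappa_j\to\infty$, and let $z^{-m}H_j\to z^{-m}H$ uniformly for $|z|\ge\frac12$. Let $q_j:[0,1]\to\B$ solve \eqref{eq:approx} with $\kappa_j$ and $H_j$. If $q_j(0)\rightharpoonup q\in\B$ and $q_j(1)\rightharpoonup\tilde q\in\B$, then $\tilde q$ is an $H$-image of $q$. Likewise, if $q\in C([0,1];\B\cap H^\infty)$ solves \eqref{eq:flow}, then $q(1)$ is an $H$-image of $q(0)$.
\end{proposition}

\subsection{Well-posedness in $H^s$}\label{subsec:steps}

\noindent{\bf Step 1: Bounds.}
By \eqref{eq:scaling} we may assume that $|b|\le\eps$ and that the data satisfy $\|q\|_{H^s}\le\eps_1$, where $\eps_1\ll\eps$. By conservation of $F$, \eqref{eq:F1} and \eqref{eq:F2}, the solutions of \eqref{eq:approx} are global, and
\[ \|q(t)\|_{H^s}\le C_0\|q(0)\|_{H^s} \]
for all $t$, $\kappa$ and $H$. We choose $\eps_1$ so that $C_0^2\eps_1\le\eps/2$.

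\medskip
\noindent{\bf Step 2: Weak convergence.}
Let $q_j\to q$ in $H^s$, $H_j\to H$ and $\kappa_j\to\infty$. Let $\tilde q_j$ be the value at time one of the corresponding solution of \eqref{eq:approx}. By Proposition \ref{prop:limit} every weak limit point of $\tilde q_j$ is an $H$-image of $q$. By Lemma \ref{lem:unique} the whole sequence converges weakly in $H^s$ to a limit $\tilde q$ which depends only on $q$ and $H$. We define $\Phi_Hq=\tilde q$. The group law follows from the composition of images.

\medskip
\noindent{\bf Step 3: Strong convergence.}
By conservation of $F$, \eqref{eq:F2} and \eqref{eq:F3},
\begin{equation}\label{eq:lsc}
\re F(q)=\lim_j\re F(\tilde q_j)\ge\re F(\tilde q)+\frac c2\limsup_j\|\tilde q_j-\tilde q\|^2_{H^s}.
\end{equation}
We apply the same argument to $\tilde q$ and $-H$. The $(-H)$-image of $\tilde q$ is $q$, so $\re F(\tilde q)\ge\re F(q)$. Hence $\tilde q_j\to\tilde q$ in $H^s$.

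Given $(H_j,q_j)\to(H,q)$ we can choose $\kappa_j\ge j$ so large that $\|\tilde q_j-\Phi_{H_j}q_j\|_{H^s}\le1/j$. Thus $\Phi$ is jointly continuous.

\medskip
\noindent{\bf Step 4: Smooth data.}
Let $q\in H^\infty$ and $s'>s$. The approximate solutions are smooth, since the vector field gains a derivative. They are uniformly bounded in $H^{s_0}$. After a further rescaling, which is independent of $\kappa$ and $t$, Proposition \ref{prop:energy} therefore applies to them with $s'$ and a larger $p$. By \eqref{eq:F1} and \eqref{eq:F2} they are uniformly bounded in $H^{s'}$. Hence they converge to $\Phi_{tH}q$ in every Sobolev space. By Proposition \ref{prop:approx} the limit solves \eqref{eq:flow}.

\medskip
\noindent{\bf Step 5: Uniqueness.}
After rescaling, an $H^\infty$ solution on a compact time interval lies in $\B$. At time $t$ it is the $tH$-image of its initial value, so it is unique. Since $H^\infty$ is dense, $\Phi$ does not depend on the scale or on $p$. This proves Theorem \ref{th:main}. \qed

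\subsection{Outline of the text}
Sections \ref{sec:diag} and \ref{sec:energy} contain the estimates at fixed time. Section \ref{sec:transfer} treats the approximate flows and their transfer matrices. In Section \ref{sec:GD} we prove Theorem \ref{th:GD} and Corollary \ref{cor:SK}, and in Section \ref{sec:tau} Theorem \ref{th:tau}.

\section{Analytic properties of the diagonalization}\label{sec:diag}

Let the integer translates of $\chi\in C_c^\infty$ form a partition of unity. The norm of $f$ in $\ell^rH^s$ is the $\ell^r$ norm of the sequence $\|\chi(\cdot-k)f\|_{H^s}$. Thus $\ell^2H^s=H^s$, and $\ell^\infty H^s$ contains the constants. We use three standard facts.
\begin{enumerate}
\item Since $s_0>-\frac12$, multiplication is bounded from $\ell^{r_1}H^{s_0+1}\times\ell^{r_2}H^{s'}$ to $\ell^rH^{s'}$ for $s'\in\{s_0,s_0+1\}$ and $\frac1r\le\frac1{r_1}+\frac1{r_2}$.
\item The operator $\int_x^\infty$ maps $\ell^1H^{s_0}$ to $\ell^\infty H^{s_0+1}\subset L^\infty$.
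\item For $z\in\Omega$ the operator $\nabla_z=\partial-z\ad J$ is invertible on $\g^\perp$ valued functions. On each eigenspace of $\ad J$ the inverse is convolution with a decaying one-sided exponential. It maps $\ell^rH^{s_0}$ to $\ell^rH^{s_0+1}$, uniformly for $|z|\le2$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:diag}]
Let $\varphi(y)=(1-e^{-y})/y$ and $\nu=\nabla_z\mu$. Equation \eqref{eq:gauge} reads $D=e^{-\ad\mu}Q-\varphi(\ad\mu)\nu$. We require that the $\g^\perp$ component vanishes:
\begin{equation}\label{eq:fixed}
\nu=Q+\big[(e^{-\ad\mu}-1)Q-(\varphi(\ad\mu)-1)\nu\big]^\perp,\qquad\mu=\nabla_z^{-1}\nu .
\end{equation}
Let first $|z|\le2$. Since $Q$ is small in $\ell^\infty H^{s_0}$, the contraction principle gives a unique small solution, and it is a convergent power series in $Q$. The $k$-linear terms $\mu^{[k]}$ and $D^{[k]}$ are built from products, projections and $\nabla_z^{-1}$. Their norms have the same majorant series for every choice of exponents in (1). Hence
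\begin{equation}\label{eq:multi}
\|\mu^{[k]}(Q_1,\dots,Q_k)\|_{\ell^rH^{s_0+1}}+\|D^{[k]}(Q_1,\dots,Q_k)\|_{\ell^rH^{s_0}}\le C^k\prod_i\|Q_i\|_{\ell^{r_i}H^{s_0}}
\end{equation}
whenever $\frac1r\le\sum\frac1{r_i}$. Moreover
\begin{equation}\label{eq:D2}
D^{[1]}=0,\qquad D^{[2]}=-\tfrac12[\nabla_z^{-1}Q,Q]^\parallel .
\end{equation}
We insert $Q=b+q$ and sort by the number of factors $q$. The terms with at least two such factors form $D^\nl$, and $\|D^\nl\|_{\ell^1H^{s_0}}\le C\|q\|_{H^{s_0}}^2$.

For $|z|=a\ge1$ we have $\mu(x,z;Q)=\mu(ax,z/a;Q^{(a)})$, and $Q^{(a)}$ has size $O(\eps a^{-\gamma})$ by \eqref{eq:scaling}. On constants $\nabla_z=-z\ad J$ is invertible for all $z\neq0$. This proves parts (1) and (3).

Let $q_j\rightharpoonup q$ and $-\frac12<s'<s_0$. Along a subsequence $q_j$ and $\nu(q_j)$ converge in $H^{s'}_{loc}$, and $\mu(q_j)$ converges in $H^{s'+1}_{loc}$. The limit is a small solution of \eqref{eq:fixed}, so it equals $\mu(q)$. For given $\mu$, \eqref{eq:fixed} is a linear equation for $Q$ which is a small perturbation of the identity. This proves part (2).

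For smooth $q$ a partial sum of the formal series solves \eqref{eq:fixed} up to any prescribed power of $1/z$. Part (4) follows from the contraction property after rescaling.
\end{proof}

We record three further consequences. First, by uniqueness $\sigma\mu(z)=\mu(\omega z)$, and $\mu$ is symmetric if $Q$ has values in $\p$.

Second, for $|z|\le2$ the linearization of \eqref{eq:fixed} at $q=0$ is solved by a Neumann series in $(i\xi-z\ad J)^{-1}$ and constant matrices. Hence the symbol of $D^\lin$ and its $\xi$ derivative are bounded. Let $M(z)$ be the value of the symbol at $\xi=0$, for general $z$. It is the derivative of $D^0$ with respect to $b$, so it is holomorphic for $|z|\ge\frac12$ and $O(1/z)$. For $|z|\le2$ the operator $(D^\lin-M)\partial^{-1}$ maps $H^{s_0}$ to $H^{s_0+1}$. By scaling,
\begin{equation}\label{eq:Dlin}
\|D^\lin f-M(z)f\|_{L^\infty}\le C|z|^{-\gamma}\|f'\|_{H^{s_0}},\qquad z\in\Omega .
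\end{equation}

Third, if $s_0=0$, then \eqref{eq:multi}, $D^{[1]}=0$ and scaling give
\begin{equation}\label{eq:Lip}
\|\mu(q)-\mu(\tilde q)\|_{L^2}+\|D(q)-D(\tilde q)\|_{L^2}\le C|z|^{-1/2}\|q-\tilde q\|_{L^2}.
\end{equation}

\section{The conserved energies}\label{sec:energy}

We prove Proposition \ref{prop:energy}. For $a=1,2,4,\dots$ define
\[ w_1(z)=\frac1{1+z^p},\qquad w_a(z)=\frac{(z/a)^p}{(1+(z/a)^p)^2}\quad(a\ge2), \]
and
\[ F=\mp2\sum_aa^{2s}F_a,\qquad F_a=\sum_{z^p=-a^p}\Res_z(w_aA). \]
The upper sign belongs to the Hermitian case of (H). Let $A_k$ be the part of $A$ which is $k$-linear in $b+q$. By definition each of its terms contains at least two factors $q$.

\subsection{The quadratic part}
Let $q_\alpha$ be the component of $q$ in the eigenspace of $\ad J$ with eigenvalue $\alpha$. By \eqref{eq:D2} and Plancherel's theorem
\[ A_2=-\frac12\sum_\alpha\int\frac{\tr\big(\hat q_\alpha(\xi)\hat q_{-\alpha}(-\xi)\big)}{i\xi/\alpha-z}\,d\xi . \]
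By the residue theorem its contribution to $F$ is
\[ B(q)=\pm\sum_\alpha\int w(i\xi/\alpha)\tr\big(\hat q_\alpha(\xi)\hat q_{-\alpha}(-\xi)\big)\,d\xi,\qquad w=\sum_aa^{2s}w_a . \]
The points $\zeta=i\xi/\alpha$ lie on $\Sigma$, where $|\arg w_a|\le\frac\pi4$. Since $p>2|s|$, we get $\re w(\zeta)\sim|w(\zeta)|\sim\langle\xi\rangle^{2s}$. If $q^*=\pm q$, then $q_{-\alpha}=\pm q_\alpha^*$ because $J$ is normal. The trace then equals $\pm|\hat q_\alpha(\xi)|^2$, and \eqref{eq:F2} follows.

\subsection{The higher order terms}
Let $k\ge3$. For dyadic $N$ let $q_{\le N}$ be the part of $q$ with frequencies $|\xi|\le N$, and let $q_N=q_{\le N}-q_{\le N/2}$, with $q_{\le1/2}=0$. Put
\[ c_N^2=\int_{N/2k<|\xi|\le N}\langle\xi\rangle^{2s}|\hat q|^2\,d\xi\quad(N\ge2),\qquad c_1=\|q_1\|_{L^2}. \]
Then $\sum c_N^2\le Ck\|q\|_{H^s}^2$.

We write $A_k(q)$ as the telescopic sum of $A_k(q_{\le N})-A_k(q_{\le N/2})$, and we split $q_{\le N/2}$ at frequency $N/2k$. The $N$th summand consists of at most $4^k$ multilinear terms. In each of them all frequencies are at most $N$, and one factor is $q_N$. The frequencies add up to zero. Hence in a nonvanishing term a second factor has its frequencies in $N/2k<|\xi|\le N$, or it equals $q_1$ if $N=1$. Call these two factors $f_1$ and $f_2$. For $a\ge1$ they satisfy
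\[ \|f_i^{(a)}\|_{H^{s_0}}\le C^ka^{-1/2}\langle N/a\rangle^{s_0}N^{-s}c_N . \]
The other factors have size $O(\eps)$ in $\ell^\infty H^{s_0}$ after rescaling. We express the residues as integrals over circles in $\Omega$ of radius $\sim a$. By \eqref{eq:multi} the term contributes to $F_a$ at most
\begin{equation}\label{eq:term}
C^k\eps^{k-2}\langle N/a\rangle^{2s_0}N^{-2s}c_N^2 .
\end{equation}

There is a gain if $a\ge2C_1kN$, where $C_1$ is a large constant. All functions on which $\nabla_z^{-1}$ acts in our term have frequencies at most $kN$. For $|z|\ge C_1kN$ the symbol $(i\xi-z\ad J)^{-1}$ can therefore be cut off smoothly to $|\xi|\le2|z|/C_1$. After rescaling to $|z|=1$ it is then a uniformly Schwartz symbol, whatever the direction of $z$. So the term extends holomorphically to $|z|\ge C_1kN$, across $\Sigma$, and \eqref{eq:multi} holds there. The sum of the residues equals an integral over the circle $|z|=C_1kN$, on which $|w_a|\le C(C_1kN/a)^p$. This gives \eqref{eq:term} with the additional factor $(C_1kN/a)^p$.

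We multiply by $a^{2s}$ and sum over $a$. The sum over $a\le N$ converges because $s>s_0$, and the sum over $a>N$ because $p>2s$. The result is at most $C^k\eps^{k-2}c_N^2$. Summation over $N$ and $k$ gives \eqref{eq:F1}. In particular the holomorphic function $F-B$ is $O(\eps^3)$ on the ball of radius $\eps$ in $H^s$. Cauchy's estimate for the second derivative gives \eqref{eq:F3}. \qed

\section{The transfer matrix in time}\label{sec:transfer}

\subsection{The Lax pair of the approximate flow}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Since $H$ commutes with $zJ+D$, we have $\cR'=[zJ+Q,\cR]$. Therefore
\[ (\cR-\cR^0)'=[zJ+b,\cR-\cR^0]+[q,\cR]. \]
We start from $\cR-\cR^0\in H^{s_0+1}$ and iterate this identity. It shows that $q\mapsto\cR-\cR^0$ is locally Lipschitz and bounded from $\B\cap H^{s'}$ to $H^{s'+1}$. Put
\[ V(z)=\sum_l\frac{\Res_{z_l}(r_\kappa\cR)}{z-z_l}. \]
Then $V'-[zJ+Q,V]$ equals the right hand side of \eqref{eq:approx} for all $z$. So \eqref{eq:approx} is equivalent to
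\begin{equation}\label{eq:zc}
[\partial_t-V,\partial-zJ-Q]=0 .
\end{equation}
The function $V$ inherits the symmetries of $\cR$. Hence the vector field has values in $\p_\C$, respectively $\p$. Under (A) we have $V(0)\in\p_\C$, and \eqref{eq:zc} at $z=0$ gives
\begin{equation}\label{eq:flux}
q_t=\partial_x\big(V(0)-V^0(0)\big).
\end{equation}
In particular the vector field vanishes at $q=0$. For $b=0$ this is clear. The mapping properties follow.

For smooth $q$ we have $\cR=\sum_{j=-1}^m\cR_jz^j+O(|z|^{-2})$ in $\Omega$. The residues of $r_\kappa$ are $O(\kappa)$. Since $p\ge m+2$, for $-1\le j\le m$
\[ \sum_l\Res_{z_l}(r_\kappa z^j)=-r_\kappa(0)\delta_{j,-1}. \]
Hence the vector field converges to $[J,\cR_{-1}]$.

For $z\in\Omega$, not a pole, define $E$ by $e^{-\mu}(\partial_t-V)e^\mu=\partial_t-E$. Then $E-E^0\in H^{s_0+1}$, and \eqref{eq:zc} becomes
\[ D_t-E'+[zJ+D,E]=0 . \]
The $\g^\perp$ component is $\nabla_zE^\perp=[D,E^\perp]$. After rescaling to $|z|\le2$ the coefficient $D$ is small in $\ell^\infty H^{s_0}$, so $E^\perp=0$. Thus
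\begin{equation}\label{eq:E}
E\in\g^\parallel,\qquad D_t=E'-[D,E].
\end{equation}
It follows that $\partial_t\tr(JD)=\partial_x\tr(J(E-E^0))$. Either $D^\lin=0$, or \eqref{eq:flux} holds. In both cases $\partial_t\tr(JD^\nl)$ is the derivative of a function in $H^{s_0+1}$, and $A(z)$ is conserved. The argument only uses that Proposition \ref{prop:diag} applies at the point $z$, which gives the last assertion.
\end{proof}

Put $\cH_\kappa=E^0=e^{-\mu^0}V^0e^{\mu^0}$. It has values in $\z$: for $b=0$ by the formula for $V$, and under (A) by \eqref{eq:E}. The function $r_\kappa\cR^0$ is meromorphic for $|z|\ge\frac12$ and vanishes at infinity. Therefore
\[ V^0(z)=r_\kappa(z)\cR^0(z)-\frac1{2\pi i}\oint_{|\zeta|=1/2}\frac{r_\kappa(\zeta)\cR^0(\zeta)}{z-\zeta}\,d\zeta,\qquad|z|\ge1 . \]
Hence $\cH_\kappa\to\cH$, and $|\cH_\kappa|\le C|z|^m$ wherever $|z|\geq1$ and $|r_\kappa|\le2$.

\subsection{A formula for the transfer matrix}
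Let $q:[0,1]\to\B$ solve \eqref{eq:approx}. A tilde denotes the value at $t=1$, and no tilde the value at $t=0$. Let $T(x;z)$ be the value at $t=1$ of the solution of
\[ \partial_tT=VT,\qquad T|_{t=0}=1 . \]
It is holomorphic away from the poles $z_l$, also at infinity.

\begin{lemma}\label{lem:T}
For $z\in\Omega$ with $|z|\ge1$, $z\neq z_l$, we have $T=e^{\tilde\mu}\Delta e^{-\mu}$ with
\begin{equation}\label{eq:T}
\Delta=e^{\cH_\kappa(z)+M(z)f(x)}\,\Theta,\qquad\|\Theta-1\|\le C\eps|z|^{-\gamma},
\end{equation}
where $\Theta$ commutes with $\z$. Here $f=0$ if $b=0$. Otherwise $f\in H^{s_0+1}$ and $f'=\tilde q-q$.
\end{lemma}

\begin{proof}
The function $\Delta(t)=e^{-\mu(t)}T(t)e^{\mu(0)}$ solves $\partial_t\Delta=E\Delta$ with $\Delta(0)=1$. So it commutes with $\z$, and at $t=1$ it tends to $e^{\cH_\kappa}$ as $x\to\infty$. By \eqref{eq:E} the function $\Delta'-D(t)\Delta+\Delta D(0)$ solves the same equation in $t$, with initial value zero. Hence
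\begin{equation}\label{eq:Delta}
\Delta'=\tilde D\Delta-\Delta D .
\end{equation}

If $b=0$, then $\Theta=e^{-\cH_\kappa}\Delta$ satisfies $\Theta=1-\int_x^\infty(\tilde D\Theta-\Theta D)$. After rescaling, $D$ and $\tilde D$ are $O(\eps^2|z|^{-2\gamma})$ in $\ell^1H^{s_0}$. This gives the bound.

If $b\neq0$, then $\g^\parallel$ is abelian, and we obtain $f$ by integrating \eqref{eq:flux} in time. By \eqref{eq:Delta}
\[ \Delta=\exp\Big(\cH_\kappa+D^\lin f-\int_x^\infty(\tilde D^\nl-D^\nl)\Big). \]
The integral is $O(\eps^2|z|^{-2\gamma})$, and we apply \eqref{eq:Dlin}.
\end{proof}

So far there is no bound for $f(x)$, and no bound at all near $\Sigma$. The maximum principle provides both. For $R\ge2$ let
\[ U_R=\{|z|<R\}\cup\{\re z^p>\tfrac12|z|^p\}. \]
Then $\partial U_R\subset\Omega$, and for large $\kappa$ there are no poles in $\overline{U_R}$. Moreover
\begin{equation}\label{eq:barrier}
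\re z^p+2R^p\ge\tfrac12|z|^p\qquad\text{on }\overline{U_R}.
\end{equation}

\begin{lemma}\label{lem:bound}
For large $\kappa$
\[ |M(z)f(x)|\le\frac C{|z|}\quad(|z|\ge1),\qquad\log\|T^{\pm1}(x;z)\|\le C(1+|z|^p)\quad(|z|\le\kappa/2). \]
The constant depends on $b$ and on a bound for $z^{-m}H$, but not on $x$, $\kappa$ or the solution.
\end{lemma}

\begin{proof}
Let $K=\sup_{|z|\ge1}|zM(z)f(x)|$. By Lemma \ref{lem:T}, on $\partial U_R$ we have
\[ \log\|T^{\pm1}\|\le C|z|^m+C K/R. \]
These functions are subharmonic and bounded above in $U_R$. By \eqref{eq:barrier} and the maximum principle
\begin{equation}\label{eq:max}
\log\|T^{\pm1}\|\le C(\re z^p+2R^p)+CK/R\qquad\text{in }U_R,
\end{equation}
with $C$ independent of $R$.

It remains to bound $K$ in the case $b\neq0$. Fix a disc $\mathbb D\subset\Omega\cap\{1<|z|<2\}$. For $v\in\p_\C$ let $|v|_*$ be the supremum over $z\in\mathbb D$ of the moduli of the real parts of the eigenvalues of $M(z)v$. By (A) the elements of $\g^\parallel$ are simultaneously diagonalizable. Hence $|\cdot|_*$ is a real seminorm, and the eigenvalues are holomorphic in $z$. They vanish at infinity, so $|v|_*=0$ implies $Mv\equiv0$. In finite dimensions this gives $|f(x)|_*\ge c_1K$ with $c_1>0$.

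By \eqref{eq:T}
\[ \sup_{\mathbb D}\max_\pm\log\|T^{\pm1}\|\ge|f(x)|_*-C. \]
Together with \eqref{eq:max} we obtain $c_1K\le CR^p+CK/R$. We fix $R$ large and conclude that $K\le C$. The bound for $T^{\pm1}$ now follows from \eqref{eq:max} in $U_R$, and from \eqref{eq:T} elsewhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Fix $x$. By Lemma \ref{lem:bound} and Montel's theorem, a subsequence of the matrices $T_j(x;\cdot)$ converges locally uniformly to an entire invertible $T$ with the required growth. By Proposition \ref{prop:diag} the functions $\mu$ at times $0$ and $1$ converge to $\mu(q)$ and $\mu(\tilde q)$. Also $\cH_{\kappa_j}\to\cH$. Hence $e^{Mf_j(x)}\Theta_j$ converges. The limit commutes with $\z$ and equals $1+O(|z|^{-\gamma})$.

For a smooth solution of \eqref{eq:flow} we use $V=\cR_+$. Then $T$ is entire and $\log\|T^{\pm1}\|\le C(1+|z|^m)$. Equations \eqref{eq:zc}--\eqref{eq:E} hold, and so does Lemma \ref{lem:T}, with $\cH$ in place of $\cH_\kappa$. Since $M(z)f(x)\to0$, the assertion follows.
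\end{proof}

\section{The Gelfand--Dickey hierarchies}\label{sec:GD}

\subsection{The Miura map}
Let $\g=\mathfrak{sl}_n$, $d=n$ and $J=e_{12}+\dots+e_{n-1,n}+e_{n1}$. Let $\sigma$ multiply the entry $(j,k)$ by $\omega^{k-j}$, and let $\rho$ be complex conjugation. Then $\p$ consists of the real traceless diagonal matrices, and (H) and (A) hold. The system $\Psi'=(zJ+Q)\Psi$ is equivalent to $L\psi=\lambda\psi$ for $\psi=\Psi_1$, where
\begin{equation}\label{eq:Miura}
L=\lambda_0+(\partial-Q_n)\cdots(\partial-Q_1),\qquad\lambda=\lambda_0+z^n .
\end{equation}
By \cite[\S3]{DS} the map $Q\mapsto L$ takes the flow of $(zJ)^k$ to $L_t=[((L-\lambda_0)^{k/n})_+,L]$. We expand $L^{m/n}$ in powers of $L-\lambda_0$. This shows that \eqref{eq:GD} corresponds to
\[ H(z)=(1+\lambda_0z^{-n})^{m/n}(zJ)^m. \]
We choose $b=\diag(b_j)$ so that $q=0$ corresponds to $L_0$. Then \eqref{eq:Miura} reads $u=\cM q+\mathcal Q(q)$, with $\cM$ linear and $\mathcal Q$ a polynomial of order at least two. We write $X^s_\C$ for the complexification of $X^s$.

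\begin{lemma}\label{lem:Miura}
Suppose that the $b_j$ have distinct real parts. Then $\cM:H^s(\R;\p_\C)\to X^s_\C$ is an isomorphism for all $s$. The polynomial $\mathcal Q$ is bounded from $H^s$ to $X_\C^s$ if $s\ge\frac{n-2}2$. If $s>\frac{n-2}2$, it is weakly continuous and bounded from $H^s$ to $X_\C^{s+1/2}$.
\end{lemma}

\begin{proof}
As a differential operator,
\[ \cM q=-\sum_j\prod_{k>j}(\partial-b_k)\,q_j\prod_{k<j}(\partial-b_k). \]
Drop the trace condition for the moment, and include the coefficient $u_1=-\sum q_j$. Applying $\cM q$ to $e^{b_1x},\dots,e^{b_nx}$ gives a triangular system. So the symbol of $\cM$ has the determinant $\pm\prod_{j<k}(i\xi+b_j-b_k)$, whose modulus is comparable to $\langle\xi\rangle^{\sum(j-1)}$. The row belonging to $u_j$ has degree at most $j-1$. Cramer's rule gives the first assertion.

When we multiply out \eqref{eq:Miura} one factor at a time, the only products which enter $u_j$ have the form $H^s\cdot H^{s+2-j}$ with $j\le n$. If $2s\ge n-2$ they lie in $H^{s+1-j}$. If in addition $s>0$ they lie in $H^{s+3/2-j}$. Weak continuity follows from local compactness and continuity at a smaller exponent.
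\end{proof}

Thus $q\mapsto u$ is a diffeomorphism near $0$. It preserves $H^\infty$ in both directions: we iterate $q=\cM^{-1}(u-\mathcal Q(q))$, where at the endpoint $\mathcal Q$ still gains any regularity less than $\frac12$.

In the situation of Theorem \ref{th:GD}(2) we take $\lambda_0=0$. Then $b$ is real, and real $q$ correspond to real $u$. The assertion follows from Theorem \ref{th:main}, whose bound keeps small solutions in the domain of the diffeomorphism.

\subsection{Real operators}
From now on $L_0=\partial^n$, $s>\frac{n-2}2$ and $s_0=0$. We fix a nonreal $\lambda_0$ whose $n$th roots $b_j$ have distinct real parts, and which is so small that $|b|,|\lambda_0|\le\eps$. Constants may depend on $\lambda_0$. Let $\mathcal N$ be the set of those $q$, in a small closed ball of $H^s$, for which $u$ is real. It is weakly closed.

For $q\in\mathcal N$
\[ \cM(q-\bar q)=(\overline\cM-\cM)\bar q+\overline{\mathcal Q(q)}-\mathcal Q(q). \]
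The operator $\overline\cM-\cM$ has lower order than $\cM$, since the principal part of $\cM$ is real. Hence
\begin{equation}\label{eq:Im}
\im q=I(q)\quad\text{on }\mathcal N,\qquad I:H^{s'}\to H^{s'+1/2}\text{ a bounded polynomial for }s'>\tfrac{n-2}2 .
\end{equation}
By \eqref{eq:F2}, $\re B(v)\ge c\|v\|_{H^s}^2-C\|\im v\|_{H^s}^2$. We use \eqref{eq:F3}, then \eqref{eq:Im} with $s'$ slightly less than $s$, and interpolation. For $q,\tilde q\in\mathcal N$ this gives
\begin{equation}\label{eq:Garding}
\re\big[F(\tilde q)-F(q)-F'(q)(\tilde q-q)\big]\ge c\|\tilde q-q\|_{H^s}^2-C\|\tilde q-q\|_{H^{-1}}^2 .
\end{equation}

\begin{lemma}\label{lem:real}
The flow \eqref{eq:approx} preserves the reality of $u$.
\end{lemma}

\begin{proof}
In the coordinate $u$ the vector field is locally Lipschitz. It suffices to show that it is real at smooth real $u$.

Let $z\in\Omega$ be large. The system has the fundamental matrix $e^\mu\exp\int_0^x(zJ+D)$. The eigenvalues of $zJ+D^0$ are the roots $\zeta_j$ of $\zeta^n=\lambda$, and their real parts are distinct. Also $\int_0^x(D-D^0)=o(|x|)$. So $\ker(L-\lambda)$ is a sum of $n$ lines. The $j$th line consists of the solutions whose Cauchy data have size $e^{x\re\zeta_j+o(|x|)}$ at both ends, and $\cR$ acts on it by $\zeta_j^m$. Let $P(\lambda)$ be the differential operator of order less than $n$ which acts in this way on $\ker(L-\lambda)$. It is determined by $L$ and $\lambda$. Hence $P(\bar\lambda)=\overline{P(\lambda)}$ if $L$ is real.

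We have $\Psi_k=z^{1-k}(\partial-Q_{k-1})\cdots(\partial-Q_1)\psi$. By symmetry $z^{1-k}V_{1k}$ is a rational function of $\lambda$. It is regular at $z=0$ and vanishes at infinity. Therefore $(V\Psi)_1=W(\lambda)\psi$, where the differential operator $W(\lambda)$ has order less than $n$, is rational in $\lambda$ and vanishes at infinity. It has the same poles and residues as $r_\kappa P$, and $r_\kappa$ is a real rational function of $\lambda$. So $W(\lambda)$ is real for real $\lambda$.

By \eqref{eq:zc}, $L_t\psi=-(L-\lambda)W(\lambda)\psi$ on $\ker(L-\lambda)$. This determines $L_t$, which is therefore real.
\end{proof}

\subsection{Low frequencies on short time intervals}
The energy does not control the last term in \eqref{eq:Garding}. We estimate that term by the transfer matrix. For measurable $Y\subset\R$ let
\[ \|v\|_Y^2=\int_Y\int_0^1\Big|\int_x^{x+y}v\Big|^2dy\,dx,\qquad e_Y(z;q)=\|\partial_x\mu\|_Y+\|D-D^0\|_Y . \]
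By Plancherel's theorem $\|v\|_\R\sim\|v\|_{H^{-1}}$.

\begin{lemma}\label{lem:short}
Let $R\ge2$, $|t|\le R^{-m}$, and let $\kappa$ be large. Solutions of \eqref{eq:approx} in $\B$ satisfy
\[ \|q(t)-q(0)\|_Y\le C\sup_{z\in\partial U_R}\big(e_Y(z;q(t))+e_Y(z;q(0))\big), \]
with $C$ independent of $R$, $\kappa$ and $Y$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is bounded. We apply Section \ref{sec:transfer} to $tH$. The function $Z(z)=T(x+y;z)-T(x;z)$ is holomorphic and bounded in $U_R$, with values in $L^2(Y\times[0,1])$.

On $\partial U_R$ we have $\|\Delta\|\le C\exp(C|t||z|^m)$, by \eqref{eq:T} and Lemma \ref{lem:bound}. By \eqref{eq:Delta}, $\Delta(x+y)=\Delta(x)\exp\int_x^{x+y}(\tilde D-D)$, and this exponent is bounded by \eqref{eq:Lip}. Since $|t||z|^m\le|z/R|^p$ on $\partial U_R$, we obtain there
\[ \|Z(z)\|\le Ce^{C|z/R|^p}\big(e_Y(z;q(t))+e_Y(z;q(0))\big). \]
By \eqref{eq:barrier} and the maximum principle, $\|Z(0)\|$ is bounded by the right hand side of the lemma.

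By \eqref{eq:flux}, $T(x+y;0)=T(x;0)\exp\int_x^{x+y}(q(t)-q(0))$. The exponent is small, and $T(x;0)^{-1}$ is bounded by Lemma \ref{lem:bound}. Hence $\|q(t)-q(0)\|_Y\le C\|Z(0)\|$.
\end{proof}

\subsection{Local well-posedness}
We prove Theorem \ref{th:GD}(1) by following Subsection \ref{subsec:steps}. The scaling $u_j\mapsto a^{-j}u_j(\cdot/a)$ makes any ball in $X^s$ small. So it suffices to treat small $q(0)\in\mathcal N$ and $|t|\le R^{-m}$, for one large $R$.

\medskip
\noindent{\bf Step 1: Bounds.}
By Lemma \ref{lem:real} the approximate solutions stay in $\mathcal N$ as long as they are small. Lemma \ref{lem:short} with $Y=\R$ and \eqref{eq:Lip} give
\[ \|q(t)\|_{H^{-1}}\le C\|q(0)\|_{L^2}+CR^{-1/2}\|q(t)\|_{L^2}. \]
We combine this with conservation of $F$ and with \eqref{eq:Garding} at the base point $0$. If $R$ is large, a continuity argument yields $\|q(t)\|_{H^s}\le C_0\|q(0)\|_{H^s}$ for $|t|\le R^{-m}$.

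\medskip
\noindent{\bf Step 2: Weak convergence.}
Let $q_j\to q$ in $\mathcal N$, $t_j\to t$ and $\kappa_j\to\infty$. As before, the values $\tilde q_j$ at time $t_j$ converge weakly to the $tH$-image $\tilde q$ of $q$. It lies in $\mathcal N$.

\medskip
\noindent{\bf Step 3: Strong convergence.}
Pass to a subsequence along which $\|\tilde q_j-\tilde q\|_{H^s}\to\delta$. Let $Y=\{|x|>x_0\}$. By local compactness $\|\tilde q_j-\tilde q\|_{\R\setminus Y}\to0$. By Lemma \ref{lem:short} and \eqref{eq:Lip},
\[ \limsup_j\|\tilde q_j-\tilde q\|_Y\le\|q-\tilde q\|_Y+C\sup_{z\in\partial U_R}\big(e_Y(z;\tilde q)+e_Y(z;q)\big)+CR^{-1/2}\delta . \]
For fixed $q$ the map $z\mapsto(\partial_x\mu,D-D^0)\in H^{-1}$ is continuous on $\partial U_R$ and tends to zero at infinity. Its range is therefore precompact. So the first two terms on the right tend to zero as $x_0\to\infty$, and
\[ \limsup_j\|\tilde q_j-\tilde q\|_{H^{-1}}\le CR^{-1/2}\delta. \]
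For large $R$, \eqref{eq:Garding} now gives $\re F(q)\ge\re F(\tilde q)+\frac c2\delta^2$. As after \eqref{eq:lsc}, time reversal shows that $\delta=0$, and joint continuity in $(t,q)$ follows.

\medskip
\noindent{\bf Step 4: Smooth data and uniqueness.}
Let $q(0)\in H^\infty$, and suppose that the approximate solutions are uniformly bounded in $H^{s'}$ for some $s'\ge s$. By \eqref{eq:Im} their imaginary parts are bounded in $H^{s'+1/2}$. We apply \eqref{eq:F1} and \eqref{eq:F2} with exponent $s'+\frac12$ to a rescaled solution. This bounds the solutions themselves in $H^{s'+1/2}$. By induction the limit is smooth. It solves \eqref{eq:flow}, so $u$ solves \eqref{eq:GD}.

Conversely, after rescaling, a smooth solution of \eqref{eq:GD} on a compact time interval is small. It then comes from a smooth solution of \eqref{eq:flow} in $\B$, which is unique by Proposition \ref{prop:limit} and Lemma \ref{lem:unique}. \qed

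\begin{proof}[Proof of Corollary \ref{cor:SK}]
The two fifth order equations have smooth local solutions \cite{KP1}, and these are solutions of \eqref{eq:GD} with $n=3$, $m=5$. By uniqueness, the solution in Theorem \ref{th:GD}(1) keeps the required form. In both cases $\|u\|_{X^{s+1}}\sim\|U\|_{H^s}$. This proves the first assertion.

For the second, let $S$ be the antidiagonal permutation matrix. We replace $\sigma$ by the composition of $\sigma^{-1}$ with $X\mapsto-SX^tS$. Then $d=6$, the admissible $H$ are spanned by the $(zJ)^m$ with $m$ prime to $6$, and $Q=\diag(w,0,-w)$. Hypotheses (H) and (A) hold. The scalar operators acting on $\Psi_1$ and $\Psi_2$ are, as in \cite{FG},
\begin{align*}
(\partial+w)\partial(\partial-w)&=\partial^3-4U\partial-2U',&W&=w/2,\\
(\partial-w)(\partial+w)\partial&=(\partial^2-U)\partial,&W&=-w,
\end{align*}
where $U=W'+W^2$. By \cite[Section 4]{KKL}, for $k=0,1,\dots$ the map $W\mapsto W'+W^2$ is a diffeomorphism from $\beta+H^k$ onto the set of $U\in\beta^2+H^{k-1}$ for which $-\partial^2+U$ is positive definite. Now apply Theorem \ref{th:main} with $s=0$.
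\end{proof}

\section{The $\tau$ function}\label{sec:tau}

\begin{proof}[Proof of Theorem \ref{th:tau}]
Let $\chi\in C_c^\infty(0,1)$ be real and nonzero, with $|\chi|\le\frac12$. By classical inverse scattering \cite{DT},
\[ \varrho_j(k)=j^{-1/2}\chi(|k|-j) \]
is the reflection coefficient of a Schwartz potential $u_j$ without eigenvalues. Write $u_j=w_j'+2w_j+w_j^2$ with $w_j\in L^2$. The trace formula \cite[Section 2]{KKL} gives
\[ \|w_j\|_{L^2}^2\le C\int\frac{k^2}{1+k^2}\,|\log(1-\varrho_j^2)|\,dk\le\frac Cj . \]
Hence $u_j\to0$ in $H^{-1}$.

The $N$th flow multiplies the reflection coefficient by $e^{it(2k)^{2N+1}}$. By Dyson's formula \cite{Dy} we may take $\tau_j(t)=\det(1+\mathbb H)$, where $\mathbb H$ is the operator on $L^2(0,\infty)$ with kernel $K(y+y')$,
\[ K(y)=\frac1{2\pi}\int\varrho_j(k)e^{iky+it(2k)^{2N+1}}\,dk . \]
It is self-adjoint, and $\|\mathbb H\|\le\frac12$. Consequently
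\[ \tr\mathbb H-\tr\mathbb H^2\le\log\tau_j(t)\le\tr\mathbb H-\tfrac14\tr\mathbb H^2 . \]
Here
\[ \tr\mathbb H=\frac i{4\pi}\int\varrho_j(k)e^{it(2k)^{2N+1}}\frac{dk}k\to0,\qquad\tr\mathbb H^2=\int_0^\infty yK(y)^2\,dy . \]
For $t=0$ we have $|K(y)|\le Cj^{-1/2}\langle y\rangle^{-2}$, so $\tau_j(0)\to1$. For all $t$ we have $\limsup_j\tau_j(t)\le1$.

Let $t<0$. For $y\le|t|j^{2N}$ the phase is not stationary, and an integration by parts gives $|K(y)|\le C_tj^{-1/2}(|y|+j^{2N})^{-1}$. This region contributes $O(j^{-1-2N})$ to $\int K^2dy=c/j$. Hence $\tr\mathbb H^2\ge\frac c2|t|j^{2N-1}$ for large $j$, and $\tau_j(t)\to0$.
\end{proof}

\begin{remark}\label{rem:BA}
By the proof of Lemma \ref{lem:unique}, the matrix $T$ in Definition \ref{def:image} is unique. The bounds in Lemmas \ref{lem:T} and \ref{lem:bound} pass to the limit. So the compactness argument of Proposition \ref{prop:limit} shows that $T(x;z)$ depends continuously on $(H,q)$. For smooth data it transports the solutions of the Lax equation from time zero to time one. Therefore the Baker--Akhiezer functions, normalized at $x=0$ and $H=0$, extend continuously to $H^s$, $s>-\frac12$, and for KdV to $H^{-1}$. These functions are the quotients by $\tau$ of the vertex operators applied to $\tau$ \cite{SW}. In this sense the vertex operators survive in $H^{-1}$, although $\tau$ does not.
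\end{remark}

\end{document}
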